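\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[top=30truemm,bottom=30truemm,left=30truemm,right=30truemm]{geometry}
\usepackage{hyperref}

\title[Abelian and symplectic fibers]{Bounding the dimension of Abelian and symplectic fibers on rationally connected and Calabi--Yau varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{setup}[thm]{Setup}
\newcommand{\age}{\operatorname{age}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
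\newcommand{\bG}{\overline{G}}

\begin{document}
\begin{abstract}
Let $X$ be a rationally connected variety or a variety of Calabi--Yau type. If $X$ is fibered by simple Abelian varieties with $v\ge1$ moduli, we prove that the fibers have dimension at most $6v+6$. If $X$ is fibered non-isotrivially by irreducible holomorphic symplectic manifolds, we bound their dimension in terms of their second Betti number. For fibrations of maximal variation beyond these bounds, the Kodaira dimension of the total space equals the dimension of the base, whatever the base is. As an application, in the K-moduli spaces of Abelian fibrations over curves of negative Kodaira dimension, the moving part of the fiber has dimension at most twelve, for all values of the numerical invariants.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper asks how large an Abelian or symplectic variety can be if it moves in a Calabi--Yau fibration whose total space is rationally connected or Calabi--Yau. We work over $\C$.

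\subsection{Calabi--Yau fibrations and their moduli}

Hashizume and Hattori \cite{HH1} constructed K-moduli spaces of Calabi--Yau fibrations over curves. In \cite{HH2} they treat fibrations of negative Kodaira dimension with Abelian or symplectic fibers, and they prove that the seminormalization of the moduli space is quasi-projective. Their tool is a quasimap from $\PP^1$ to a Baily--Borel compactification, which records the moduli map together with the discriminant. The construction applies to fibers of any dimension, and one would like to know which moduli maps occur.

The same question arises over any base. Boundedness theorems for Calabi--Yau fibrations, such as those of \cite{HH1,EFGMS,Zhu}, begin by fixing the dimension of the total space. We show that the dimension of the moving Abelian and symplectic fibers is already controlled by the base.

\subsection{Multiple fibers}

Consider a non-isotrivial family of simple $g$-dimensional Abelian varieties over $\PP^1$. If it is semistable, its Hodge bundle is ample and has degree at least $g$, so the total space has Kodaira dimension one for $g\ge3$. Multiple fibers defeat this argument. They turn the base into an orbifold, and ample line bundles on Fano orbifolds can have arbitrarily small degree. Multiple fibers appear on minimal models even when the family has a section, and we put no restriction on them.

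\subsection{Main results and key idea: Tails}

A fibration $f\colon X\to S$ is called {\em Abelian} if its general fibers are birational to Abelian varieties. Let $A$ be the Albanese variety of the geometric generic fiber. It is isogenous to the product of its {\em isotypic factors}, which are powers of pairwise non-isogenous simple Abelian varieties. A factor is {\em constant} if it is isogenous to an Abelian variety defined over $\C$, and {\em elliptic} if it is a power of an elliptic curve. We write $A^\flat$ for the product of the factors that are neither constant nor elliptic.

We call $f$ {\em symplectic} of relative dimension $2m$ if a general fiber $F$ has dimension $2m$ and $H^0(F,\Omega^2_F)=\C\sigma$ with $\sigma^m\neq0$. In both cases $\Var(f)\le\dim S$ denotes the dimension of the image of the period map. We impose the following condition on the total space.
\begin{itemize}
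\item[$(*)$] $X$ is rationally connected, or birational to a projective variety $X_0$ that carries an lc pair $(X_0,\Delta)$ with $K_{X_0}+\Delta\equiv0$.
\end{itemize}

\begin{thm}\label{thm--main--abelian}
Let $f\colon X\to S$ be an Abelian fibration such that $X$ satisfies $(*)$, and put $v=\Var(f)$. Then every isotypic factor of $A^\flat$ has dimension at most $6(v+1)$, and
\[
\dim A^\flat\le 6v(v+1).
\]
In particular, if $A$ is simple and not constant, then $\dim X\le7\dim S+6$.
\end{thm}

A corresponding bound holds for the Abelian part of an arbitrary Calabi--Yau fiber (Corollary \ref{cor--general--fiber}). For the symplectic case, put $N(\rho):=\max\{n\mid\varphi(n)\le\rho\}$, where $\varphi$ is Euler's function.

\begin{thm}\label{thm--main--symplectic}
Let $f\colon X\to S$ be a symplectic fibration of relative dimension $2m$ such that $X$ satisfies $(*)$ and $v=\Var(f)\ge1$. Let $\rho$ be the rank of the transcendental lattice of a very general fiber. Then
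\[
m\le N(\rho)(v+1)\le N(\rho)(\rho-1).
\]
\end{thm}

The last bound does not involve $S$. For instance, no variety satisfying $(*)$ is fibered non-isotrivially by manifolds of $K3^{[m]}$-type with $m>1386$, or of generalized Kummer type with $m>90$.

For maximal variation we obtain an equality for the Kodaira dimension. It has the shape of Viehweg's inequality $\kappa(X)\ge\kappa(F)+\Var(f)$ (see \cite{Ka85}), with the hypothesis $\kappa(S)\ge0$ removed.

\begin{thm}\label{thm--main--kodaira}
Let $f\colon X\to S$ be an Abelian or symplectic fibration with $\Var(f)=\dim S=b\ge1$. Then $\kappa(X)=b$ in each of the following cases.
\begin{enumerate}
\item $f$ is Abelian and every non-constant isotypic factor of $A$ has dimension greater than $6(b+1)$.
\item $f$ is Abelian, $b=1$, and the non-constant factors of $A$ have total dimension greater than $12$.
\item $f$ is symplectic of relative dimension $2m$ and $m>N(\rho)(b+1)$.
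\end{enumerate}
\end{thm}

Case (1) applies to the $s$-th fibered power of any Abelian fibration of maximal variation once $s>6(b+1)$. For the fibrations of \cite{HH2}, we obtain the following.

\begin{cor}\label{cor--K-moduli}
Let $f\colon X\to\PP^1$ be a klt-trivial fibration with $K_X\equiv-uf^*\mathcal{O}(1)$ and $u\ge0$.
\begin{enumerate}
\item If the general fibers are Abelian varieties, then $A$ is isogenous to the product of a constant Abelian variety and one of dimension at most $12$.
\item If the general fibers are birational to irreducible holomorphic symplectic manifolds of dimension $2m$ and second Betti number $b_2$, and if $m>2N(b_2-1)$, then the moduli map is constant.
\end{enumerate}
\end{cor}

The condition in (2) reads $m>132$ for $K3^{[m]}$-type and $m>36$ for generalized Kummer type. In that range the quasimap of $f$ is constant.

We now explain the proof. The main point can be seen on the affine line.

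\begin{ex}
Take an Abelian variety of dimension $g$ over $\C(t)$ with no constant part and with semistable reduction on $\mathbb{A}^1$. The Hodge bundle of its N\'eron model has degree at least $g$. The fiber at infinity accounts for the age of an automorphism of finite order, and this age is at most $5g/6$ because the automorphism preserves a lattice. Hence the moduli part has degree at least $g/6$, however large the multiplicity at infinity is. Equality holds for the powers of $y^2=x^3+x+t$.
\end{ex}

We extend this estimate to {\em tails}, that is, orbifold trees of rational curves with one unrestricted point. A tail has a {\em cost}, and the cost is at least one sixth of the dimension of the part of $A$ that moves along any one component. On the other hand, if the adjoint divisor of the canonical bundle formula on the period image is not big, then bend-and-break produces a tail through a very general point whose cost is arbitrarily close to, or less than, $v+1$. The theorems follow by comparing the two bounds. It is essential to control a whole tree, since a single component may have many orbifold points.

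\subsection{Related works}

On an irreducible holomorphic symplectic manifold, the fibers of a fibration have the same dimension as the base \cite{Mat}. Koll\'ar and Larsen \cite{KL} studied uniruled quotients of a fixed Abelian variety by means of ages, and their work is the closest isotrivial analogue of ours. Age estimates of the kind in Lemma \ref{lem--sixth} go back to Tai \cite{Tai}. The Kodaira dimension of powers of the universal Abelian variety is computed with modular forms in \cite{Ma,PSS}. For a fixed family, the positivity of high fibered powers is the theme of \cite{CHM}. Our bounds are uniform over all families with a given number of moduli.

The subsheaves of $\Omega^p_X$ that we use are those in Campana's refinement of the Kodaira dimension \cite{Ca}. Our bend-and-break argument follows Miyaoka--Mori \cite{MM}; see \cite{CT} for stacks. The idea of breaking off trees at all the fixed points at once, which gives the constant $v+1$, is due to Jovanovic--Lehmann--Riedl \cite{JLR}. We prove the version that we need.

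For further developments of the moduli theory, see \cite{BFMT,Hat26,HM}. Xu \cite{Xu} bounds $b_2$ of a symplectic manifold from above in terms of its dimension. Theorem \ref{thm--main--symplectic} is an inequality in the opposite direction, for the manifolds that move in a variety satisfying $(*)$. We do not use these four papers.

We do not know whether the quadratic bound in Theorem \ref{thm--main--abelian} can be made linear, and our constants are probably not optimal. Subsection \ref{subsec--examples} gives lower bounds.

\subsection{Structure of the paper}

Section \ref{sec--pre} contains the estimates on ages and the Hodge-theoretic setting. In Section \ref{sec--disc} we define a discriminant on the period image and construct differential forms on $X$ from it. In Section \ref{sec--tails} we prove the two bounds for the cost of a tail. Section \ref{sec--proofs} contains the proofs of the main results, two further applications, and the examples.

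\section{Preliminaries}\label{sec--pre}

\subsection*{Notations and conventions}
\begin{enumerate}
\item A {\em fibration} is a surjective morphism of smooth projective varieties with connected fibers. Our statements are birational, and we apply them to singular varieties through resolutions. Boundaries have rational coefficients.
\item Let $G$ be a finite group. A {\em $G$-cover} is a finite morphism $T'\to T=T'/G$ from a normal, possibly disconnected, scheme that is generically a $G$-torsor. The inertia group of a prime divisor $P'\subset T'$ is cyclic, say of order $e$. Its {\em canonical generator} $\gamma_{P'}$ is defined by $\gamma_{P'}^*w\equiv e^{2\pi i/e}w \bmod w^2$, where $w$ is a uniformizer at $P'$.
\item If a linear map of finite order has eigenvalues $e^{2\pi i\alpha_1},\dots,e^{2\pi i\alpha_r}$ with $0\le\alpha_j<1$, its {\em age} is $\sum\alpha_j$. If $E$ is a $G$-equivariant vector bundle and $\gamma\in G$ fixes a point $y$, then $\age_E(\gamma,y)$ is the age of $\gamma$ on the {\em dual} fiber $E_y^\vee$. It is locally constant on the fixed locus of $\gamma$.
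\end{enumerate}

\subsection{Ages}

\begin{lem}\label{lem--RR}
Let $\pi\colon T'\to\PP^1$ be a $G$-cover and $E$ a nef $G$-equivariant vector bundle of rank $r$ on $T'$. Choose a point $x'$ over each $x\in\PP^1$, and put
\[
c:=\frac{\deg E}{|G|}+\sum_{x\ne\infty}\age_E(\gamma_{x'},x'),\qquad h:=\dim H^0(T',E^\vee)^G.
\]
Let $r'$ be the number of eigenvalues of $\gamma_{\infty'}$ on $E_{\infty'}$ different from $1$. Then $r'\le r-h$ and
\[
c\ge\age_E(\gamma_{\infty'}^{-1},\infty')+(r-h-r').
\]
\end{lem}

\begin{proof}
Since $E$ is nef, a nonzero section of $E^\vee$ on a connected component of $T'$ has no zeros. The group $G$ permutes the components transitively. Thus $H^0(T',E^\vee)^G$ injects into the $\gamma_{\infty'}$-invariant part of $E^\vee_{\infty'}$, and $h\le r-r'$.

Put $F:=(\pi_*E^\vee)^G$. At a point $x'$ with ramification index $e$, the inclusion $\pi^*F\subset E^\vee$ has colength $e\cdot\age_E(\gamma_{x'},x')$. Hence $\deg F=-c-\age_E(\gamma_{\infty'},\infty')$, and Riemann--Roch gives
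\[
h\ge r-c-\age_E(\gamma_{\infty'},\infty').
\]
The ages of $\gamma_{\infty'}$ and its inverse add up to $r'$, so the lemma follows.
\end{proof}

Apply the lemma to a cover with three branch points and to the trivial bundle attached to a representation of $G$. We recover the known inequality (cf.~\cite{FG})
\begin{equation}\label{eq--subadditive}
\age(\gamma_1\gamma_2)\le\age(\gamma_1)+\age(\gamma_2),
\end{equation}
valid in every representation of a finite group.

\begin{lem}\label{lem--sixth}
Let $\gamma$ be an automorphism of finite order of a vector space $W$, with $r'$ eigenvalues different from $1$. If the characteristic polynomial of $\gamma$ on $W\oplus W^\vee$ has rational coefficients, then $\age(\gamma)\ge r'/6$.
\end{lem}

\begin{proof}
Let $\|x\|$ be the distance from $x$ to $\Z$. An eigenvalue $e^{2\pi ix}$ contributes at least $\|x\|$ to the age. For each $n\ge2$, all primitive $n$-th roots of unity have the same multiplicity in $W\oplus W^\vee$. It is therefore enough to show that the average of $\|k/n\|$ over $k\in(\Z/n)^\times$ is at least $1/6$.

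For $n=6$ and $n=10$ the averages are $1/6$ and $1/5$. For every other $n\ge2$, the average of $\cos(2\pi k/n)$ is $\mu(n)/\varphi(n)\le1/6$, where $\mu$ is the M\"obius function. We conclude by the elementary inequality $5\|x\|\ge1-\cos2\pi x$.
\end{proof}

\subsection{Differential forms}

\begin{lem}\label{lem--no--forms}
Let $X$ be a smooth projective variety satisfying $(*)$. Then every invertible subsheaf $\mathcal{L}\subset\Omega^p_X$ with $p>0$ has $\kappa(\mathcal{L})\le0$.
\end{lem}

\begin{proof}
If $X$ is rationally connected, no positive tensor power of $\Omega^1_X$ has a nonzero section \cite[IV.3.8]{Ko96}. In the other case we may assume that $X\to X_0$ is a morphism. If $\kappa(\mathcal{L})>0$, then $\mathcal{L}$ induces a rank one subsheaf of $\Omega^{[p]}_{X_0}$ of positive degree on general complete intersection curves. By \cite[Theorem 2.1]{CP}, the orbifold cotangent sheaf of $(X_0,\Delta)$ on an adapted cover is generically semipositive. It has degree zero, so it is semistable, and so are its reflexive exterior powers. It contains the pullback of $\Omega^1_{X_0}$ in codimension one, which is a contradiction.
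\end{proof}

\subsection{Hodge data}

We treat the Abelian and symplectic cases together.

\begin{defn}[Hodge datum]\label{defn--datum}
A {\em Hodge datum} on a smooth projective variety $X$ consists of the following.
\begin{enumerate}
\item A smooth projective variety $X'$ with a faithful action of a finite group $G$ such that $\C(X')^G=\C(X)$.
\item A $G$-equivariant fibration $h\colon X'\to Y$ with $v:=\dim Y\ge1$. The kernel of the action on $Y$ is denoted by $G_0$, and $\bG:=G/G_0$.
\item A $G$-equivariant polarized variation of integral Hodge structures $V$ on the complement $Y^\circ$ of an invariant simple normal crossing divisor, with unipotent local monodromy and generically finite period map. It is of one of two types.
\begin{itemize}
\item[(A)] $V$ has weight $k=1$ and Hodge numbers $(r,r)$. We put $m:=1$ and $\tau:=1/6$. We require that every Hodge endomorphism of a very general fiber $V_y$ extends to $V$.
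\item[(S)] $V$ has weight $k=2$ and Hodge numbers $(1,\rho-2,1)$. An integer $m\ge1$ is given, and we put $r:=1$ and $\tau:=1/N(\rho)$.
\end{itemize}
We write $E$ for the canonical extension of $F^k(V\otimes\mathcal{O}_{Y^\circ})$ to $Y$.
\item A $G$-equivariant embedding of variations $V_\Q\subset R^kh_*\Q$ over a dense open subset, such that the wedge product $(\det E)^{\otimes m}\to h_*\Omega^{kmr}_{X'/Y}$ is nonzero there.
\end{enumerate}
The datum satisfies the {\em Reid--Tai condition} if $m\cdot\age_E(\gamma,y)\notin(0,1)$ for all $\gamma\in G_0$ and $y\in Y$.
\end{defn}

The bundle $E$ has rank $r$ and is nef \cite{Ka81,FF}. The line bundle $\det E$ is big, because the period map is generically finite and $\det E$ is pulled back from an ample $\Q$-line bundle on the Baily--Borel compactification.

\begin{lem}\label{lem--construction}
Let $f\colon X_1\to S$ be a fibration that is equivariant for a finite group $G_1$ acting faithfully on $X_1$. Let $X$ be a smooth projective model of $X_1/G_1$. Let $V_\Q\subset R^kf_*\Q$ be a $G_1$-invariant subvariation over a dense open subset $S^\circ$, whose period map has an image of dimension $v\ge1$. Assume one of the following.
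\begin{itemize}
\item $k=1$, and the Albanese map of a general fiber is surjective.
\item $k=2$, $f$ is symplectic of relative dimension $2m$, and $V_\Q$ is the transcendental part.
\end{itemize}
Then $V_\Q$ gives a Hodge datum on $X$ with $\dim Y=v$. It satisfies the Reid--Tai condition in each of the following cases.
\begin{enumerate}
\item $G_1=1$ and $v=\dim S$.
\item $k=1$, and $V$ has no constant or elliptic factor over any finite cover of $S^\circ$.
\item $k=2$ and $m\ge N(\rho)$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose an invariant lattice and an invariant polarization. Let $G$ be the image of $\pi_1([S^\circ/G_1])$ in $G_1\times GL(V/3V)$, and let $S'\to S^\circ$ be the connected cover defined by the kernel. The period map is a $G$-equivariant algebraic morphism from $S'$ to the quotient of the period domain by the principal congruence subgroup of level $3$ \cite{BB,Bo}. This subgroup is torsion free, so $V|_{S'}$ is pulled back from the quotient.

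Let $\C(Y)$ be the algebraic closure in $\C(S')$ of the function field of the period image. Take equivariant smooth models $Y$ of this field and $X'$ of $X_1\times_SS'$. Then (1) and (2) of Definition \ref{defn--datum} hold, and $V$ descends to an open subset $Y^\circ$. Its local monodromy is quasi-unipotent and trivial modulo $3$, hence unipotent. The monodromy group acts on the lattice of Hodge endomorphisms of a very general fiber through a finite group, and trivially modulo $3$. Hence it acts trivially, and (3) holds.

Let $y\in Y$ be general, and let $F\subset X'_y$ be a general fiber over $S'$. The local system $V$ is constant on $S'_y$. By the global invariant cycle theorem \cite[4.1.1]{De}, the image of $H^k(X'_y,\Q)\to H^k(F,\Q)$ contains $V_{\Q,y}$. The inverse images of the spaces $V_{\Q,y}$ form a subvariation of $R^kh_*\Q$ that surjects onto $V_\Q$. By semisimplicity and averaging, this surjection has a $G$-equivariant section. The wedge product in (4) is nonzero because its restriction to $F$ is nonzero.

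It remains to check the Reid--Tai condition. In case (1) we have $G_0=1$. In general an element $\gamma\in G_0$ acts as an automorphism of the variation $V$. In case (3), its eigenvalue on $E$ has order at most $N(\rho)$, so its age is either $0$ or at least $1/m$.

In case (2), suppose that $\gamma$ acts non-trivially on $V$. Then $W:=\ker\Phi_n(\gamma)$ is a nonzero subvariation for some cyclotomic polynomial $\Phi_n$ with $n\ge2$. If $n=2$, then $W$ has rank at least four, so the age is at least one. Let $n\ge3$. If every eigenspace of $\gamma$ on $W_\C$ had pure Hodge type, then the Hodge filtration of $W$ would be flat and $W$ would be a constant factor. Hence two conjugate eigenvalues occur on $E$, and again the age is at least one.
\end{proof}

\begin{lem}\label{lem--age--bound}
Given a Hodge datum, let $\gamma\in G$ fix a point $y\in Y$, possibly outside $Y^\circ$. If $\gamma$ has $r'$ eigenvalues different from $1$ on $E_y$, then $\age_E(\gamma,y)\ge\tau r'$.
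\end{lem}

\begin{proof}
Let $e$ be the order of $\gamma$. In coordinates that linearize $\gamma$, a general monomial arc gives a holomorphic disk centered at $y$, whose punctured disk maps to $Y^\circ$, and on which $\gamma$ acts by $w\mapsto e^{2\pi i/e}w$. The pullback of $V$ descends to a local system of $\Z$-modules on the punctured disk with coordinate $w^e$. Let $\mathcal{V}$ be the canonical extension of $V\otimes\mathcal{O}_{Y^\circ}$. The action of $\gamma$ on $\mathcal{V}_y$ is conjugate to the semisimple part of the monodromy of this local system, or to its inverse. Hence its characteristic polynomial has integer coefficients.

In type (A), the graded pieces of $\mathcal{V}_y$ are $E_y$ and $E_y^\vee$, and Lemma \ref{lem--sixth} applies. In type (S), the eigenvalue on $E_y$ has degree at most $\rho$ over $\Q$, so its order is at most $N(\rho)$.
\end{proof}

\section{The discriminant on the period image}\label{sec--disc}

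In this section and the next, we fix a Hodge datum on $X$. For $\bar\gamma\in\bG$ fixing $y\in Y$, put
\[
a(\bar\gamma,y):=m\cdot\min\{\age_E(\gamma,y)\mid\gamma\in G\text{ lifts }\bar\gamma\}.
\]
This function is non-negative, invariant under conjugation, and locally constant in $y$. It vanishes for $\bar\gamma=1$, and it is subadditive in $\bar\gamma$ by \eqref{eq--subadditive}.

\begin{setup}\label{setup}
Take a projective resolution $Z\to Y/\bG$ and a simple normal crossing divisor $D\subset Z$ with the following properties.
\begin{itemize}
\item $Z\setminus D$ maps isomorphically onto an open subset over which $Y\to Y/\bG$ is \'etale.
\item Every prime divisor on $X$ dominates either $Z$ or a prime divisor on $Z$.
\end{itemize}
For the second property, note that a dominant rational map sends only finitely many prime divisors into codimension two or more. Their valuations restrict to divisorial valuations of $\C(Y)^G$, and we extract these.

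Let $Z'\to Z$ be the normalization in $\C(Y)$. It is a $\bG$-cover with an equivariant birational morphism $Z'\to Y$, and we also regard $a$ as a function on $Z'$. A power of $(\det E)^{\otimes m}$ descends to $Y/\bG$. Thus $(\det E)^{\otimes m}$ defines a nef and big $\Q$-divisor $L$ on $Z$.
\end{setup}

\begin{defn}[Discriminant]\label{defn--disc}
Let $P\subset Z$ be a prime divisor and $P'\subset Z'$ a prime divisor over it. For $j\ge1$, let $a_P(j)$ be the value of $a(\gamma_{P'}^j,\cdot)$ along $P'$. It is periodic in $j$ and takes the value $0$. Hence $(1-a_P(j))/j$ attains a positive maximum, say at $j=j_P$. We put
\[
a_P:=a_P(j_P),\qquad b_P:=1-\frac{1-a_P}{j_P},\qquad B:=\sum_Pb_PP.
\]
If $P\not\subset D$, then $j_P=1$ and $a_P=b_P=0$.
\end{defn}

\begin{prop}\label{prop--forms}
Suppose that the Reid--Tai condition holds, and put $p:=v+kmr$. Then there is an invertible subsheaf $\mathcal{L}\subset\Omega^p_X$ with $\kappa(\mathcal{L})\ge\kappa(K_Z+B+L)$.
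\end{prop}

\begin{proof}
At the generic point of $X'$, Definition \ref{defn--datum} (4) gives an equivariant injection
\[
h^*\bigl(\omega_Y\otimes(\det E)^{\otimes m}\bigr)\longrightarrow h^*\omega_Y\otimes\Omega^{kmr}_{X'/Y}\longrightarrow\Omega^p_{X'}.
\]
Its image descends to a saturated invertible subsheaf $\mathcal{L}\subset\Omega^p_X$. For sufficiently divisible $\ell$, a nonzero section $s$ of $\ell(K_Z+B+L)$ defines a nonzero rational section $\tilde s$ of $\mathcal{L}^{\otimes\ell}$. It suffices to show that $\tilde s$ is a regular section of $(\Omega^p_X)^{\otimes\ell}$ at the generic point of each prime divisor $F\subset X$.

Let $F'$ be a prime divisor over $F$ on the normalization of $X$ in $\C(X')$. We work in its local ring. Let $w$ be a uniformizer, and let $\gamma=\gamma_{F'}\in G$ have order $e$. Choose a frame $\eta_1,\dots,\eta_r$ of $h^*E$ with $\gamma^*\eta_i=e^{2\pi i\alpha_i}\eta_i$ and $0\le\alpha_i<1$. Then $\alpha:=\sum\alpha_i$ is the value of $\age_E(\gamma,\cdot)$ along the image of $F'$.

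Let $\Omega_{\mathrm{rel}}$ be the quotient of $\Omega^1(\log F')$ by the saturation of the forms pulled back from $Y$. We claim that $\eta_i\in\bigwedge^k\Omega_{\mathrm{rel}}$. This is clear if $F'$ dominates $Y$. Otherwise $F'$ dominates a prime divisor $P'\subset Z'$, and we take a semistable reduction over the generic point of $P'$. The canonical extension of a unipotent variation commutes with pullback, and on a semistable model the sections of its top Hodge bundle are relative logarithmic forms \cite{St}. The property of being logarithmic along a divisorial valuation can be checked after a finite extension. This proves the claim.

The element $\gamma$ acts trivially on $\Omega^1(\log F')$ modulo $w$. Hence $\eta_i$ is divisible by $w^{e\alpha_i}$ in $\bigwedge^k\Omega_{\mathrm{rel}}$. Thus the form $\theta:=(\eta_1\wedge\dots\wedge\eta_r)^m$, which is the image of a generator of $h^*(\det E)^{\otimes m}$, is divisible by $w^{em\alpha}$. Note that $\Omega^p(\log F')$ is the pullback of $\Omega_X^p(\log F)$. Therefore $\tilde s$ is regular along $F$ whenever its pullback is divisible by $w^{e\ell}$ in $\Omega^p(\log F')^{\otimes\ell}$.

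Suppose that $F$ dominates a prime divisor $P\subset Z$ with local equation $t$, and put $j:=\ord_Ft$. The action on a uniformizer of $P'$ shows that $\gamma$ lifts $\gamma_{P'}^j$. Hence $m\alpha\ge a_P(j)$. Let $\omega$ be a local generator of $K_Z+P$. The pullback of $\tilde s$ is a regular multiple of $t^{\ell(1-b_P)}(\omega\wedge\theta)^{\otimes\ell}$, and by Definition \ref{defn--disc},
\[
j(1-b_P)+m\alpha\ge(1-a_P(j))+a_P(j)=1.
\]
So $\tilde s$ is regular along $F$.

Suppose that $F$ dominates $Z$. Then $\gamma\in G_0$, and we may take the $\eta_i$ to be pulled back from $Y$. If $\omega$ is a nonzero rational top form on $Z$, the pullback of $\tilde s$ is a unit times $(\omega\wedge\theta)^{\otimes\ell}$. If $m\alpha\ge1$, we conclude as before. Otherwise $\alpha=0$ by the Reid--Tai condition. Then $\omega\wedge\theta$ is a regular $\gamma$-invariant form, so it descends to a regular form on the quotient by $\gamma$. This quotient is unramified over $F$, which completes the proof.
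\end{proof}

\section{Tails}\label{sec--tails}

\subsection{The cost of a tail}

\begin{defn}[Tail]
A {\em tail} consists of a connected projective nodal curve $T$ of arithmetic genus zero, a smooth point $\infty\in T$, an admissible $\bG$-cover $T'\to T$, and an equivariant morphism $\psi\colon T'\to Y$. Here {\em admissible} means that $T'$ is nodal, $T'\to T=T'/\bG$ is generically a torsor, the nodes of $T'$ are the points over the nodes of $T$, and the canonical generators on the two branches at a node are inverse to each other. The {\em cost} of the tail is
\[
\operatorname{cost}(T):=\frac{m\deg\psi^*E}{|\bG|}+\sum_xa(\gamma_{x'},\psi(x')),
\]
where $x$ runs over the smooth points of $T$ other than $\infty$, and $x'$ is any point over $x$.
\end{defn}

The nodes and the point $\infty$ are not charged, although the cover may ramify there.

\begin{prop}\label{prop--lower}
For every irreducible component of $T'$, there is a finite morphism onto it from a connected smooth curve $\widetilde T$ such that
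\[
\operatorname{cost}(T)\ge m\tau\bigl(r-h^0(\widetilde T,E^\vee|_{\widetilde T})\bigr).
\]
\end{prop}

\begin{proof}
Regard $T$ as a tree rooted at $\infty$. For a component $R\cong\PP^1$ of $T$, let $\infty_R\in R$ be $\infty$ if $\infty\in R$, and the node joining $R$ to its parent otherwise. Let $R'$ be the normalization of the preimage of $R$, and put
\[
c(R):=\frac{m\deg E|_{R'}}{|\bG|}+\sum_{x\in R\setminus\{\infty_R\}}a(\gamma_{x'},\psi(x')).
\]
This sum includes the nodes joining $R$ to its children.

Remove $\infty_R$ and the branch points from $R$. The fundamental group of the complement is freely generated by loops around the branch points other than $\infty_R$. We lift the monodromy of each loop to an element of $G$ that attains the minimum in the definition of $a$. This gives a $G$-cover $\widetilde R\to R$ that factors through $R'$, and the number $c$ of Lemma \ref{lem--RR} for $E|_{\widetilde R}$ equals $c(R)/m$. Let $\gamma\in G$ be the canonical generator at a point over $\infty_R$, with image $\bar\gamma\in\bG$, and let $y\in Y$ be the image of that point. In the notation of Lemma \ref{lem--RR},
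\[
c(R)\ge m\cdot\age_E(\gamma^{-1},y)+m(r-h-r'),\qquad r-h-r'\ge0.
\]
Using Lemma \ref{lem--age--bound} for the second inequality, we obtain
\begin{equation}\label{eq--component}
c(R)\ge a(\bar\gamma^{-1},y),\qquad c(R)\ge m\tau(r-h).
\end{equation}

If $R$ has a parent $R_1$, then $a(\bar\gamma^{-1},y)$ is the term of $c(R_1)$ at the node $\infty_R$, by admissibility. Hence, by induction from the leaves, $c(R)$ is at most the part of $\operatorname{cost}(T)$ carried by $R$ and its descendants. All terms of $\operatorname{cost}(T)$ are non-negative since $E$ is nef. Thus $c(R)\le\operatorname{cost}(T)$ for every $R$. Finally, $h\le h^0(\widetilde T,E^\vee|_{\widetilde T})$ for every connected component $\widetilde T$ of $\widetilde R$. The assertion follows from \eqref{eq--component}.
\end{proof}

\subsection{Bend-and-break}

\begin{prop}\label{prop--upper}
Suppose that $K_Z+B+L$ is not big. Let $c_0>v+1$, and let $Y^{\mathrm{gen}}\subset Y$ be the complement of a countable union of proper closed subsets. Then there is a tail of cost less than $c_0$ such that the image of some component of $T'$ is a curve meeting $Y^{\mathrm{gen}}$.
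\end{prop}

We use the theorem of Abramovich--Vistoli \cite[Theorem 1.4.1]{AV}: balanced twisted stable maps of fixed genus, degree and number of markings to a proper tame Deligne--Mumford stack with projective coarse space form a proper algebraic stack over the Noetherian base. For the target $[Z'/\bG]$, such a map gives an admissible $\bG$-cover of the coarse curve, branched only over nodes and markings, with an equivariant morphism to $Z'$ \cite{ACV}.

\begin{proof}
{\it Step 1: The initial curve.} Write $K_Z+B+L=K_0+\Lambda$, where
\[
K_0:=K_Z+\sum_P\Bigl(1-\frac1{j_P}\Bigr)P,\qquad\Lambda:=L+\sum_P\frac{a_P}{j_P}P,
\]
and $P$ runs over the components of $D$. Choose a rational $\epsilon\in(0,1)$ with $v+1<(1-\epsilon)c_0$. Since $\Lambda$ is big, $K_0+(1-\epsilon)\Lambda$ is not pseudo-effective. By \cite[Theorem 0.2]{BDPP}, it is negative on a covering family of curves. Thus there is a morphism $u\colon C\to Z$ from a smooth projective curve, passing through a very general point, with
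\[
\delta:=-K_0\cdot C>(1-\epsilon)\Lambda\cdot C>0.
\]
After replacing $C$ with a finite cover, we may assume that all coefficients of $u^*P$ are divisible by $j_P$, for every $P$. Fix an ample divisor $H_0$. For a small rational $\eta>0$, the divisor $H:=L+\eta H_0$ is ample and
\begin{equation}\label{eq--d}
d:=H\cdot C+\sum_P\frac{a_P+\eta}{j_P}\,P\cdot C<\frac{c_0\delta}{v+1}.
\end{equation}

Consider balanced twisted stable maps of genus zero to $[Z'/\bG]$ with $H$-degree less than $c_0$, with one marking $\infty$, and with fewer than $c_0/\eta$ other markings. Each of them defines a tail through $Z'\to Y$. We call such a map {\em small} if this tail has cost less than $c_0$. Let $W\subset Z$ be the union of the images of the non-contracted components of all small maps. It suffices to show that $W$ contains all but finitely many points of $u(C)$. Indeed, all but countably many points of $u(C)$ lie outside $D$ and have all their preimages in $Y^{\mathrm{gen}}$.

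\smallskip
{\it Step 2: Reduction to positive characteristic.} Spread out all the data over a finitely generated ring $R_0\subset\C$ that contains $1/|G|$ and the $|G|$-th roots of unity. We may assume that smoothness, normality, geometric irreducibility, ampleness and the normal crossing property are preserved in the fibers. The chosen roots of unity define canonical generators and ages in every fiber. The function $a$ is still locally constant on fixed loci. It is also still subadditive, since representations of subgroups of $G$ lift to characteristic zero.

Small maps form a stack of finite type over $R_0$, because the cost is locally constant in families. Hence $W$ spreads out to a constructible set. It is therefore enough to prove that $W\cap u(C)$ is infinite over the algebraic closure $\Bbbk$ of each finite residue field of $R_0$. From now on we work over $\Bbbk$ and its extensions.

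\smallskip
{\it Step 3: Bending.} Let $u_q\colon C_q\to Z$ be the composition of $u$ with a $\Bbbk$-linear Frobenius morphism of degree $q$. The curve $C_q$ has the same genus $g_C$ as $C$. Every component of $\operatorname{Mor}(C_q,Z)$ through $u_q$ has dimension at least $-qK_Z\cdot C+v(1-g_C)$ \cite[II.1]{Ko96}.

Near $u_q$, pulling back $P$ defines a morphism from this scheme to the smooth variety $\operatorname{Sym}^{qP\cdot C}C_q$. The divisors whose coefficients are divisible by $j_P$ form an irreducible closed subset of codimension $(1-1/j_P)\,qP\cdot C$. Hence the morphisms that satisfy all these divisibility conditions form a set of dimension at least $q\delta+v(1-g_C)$ at $u_q$. Put
\[
n:=\Bigl\lfloor\frac{q\delta+v(1-g_C)}{v+1}\Bigr\rfloor.
\]
By \eqref{eq--d}, we can take $q$ so large that $n>0$ and $qd<nc_0$.

Choose distinct points $p_1,\dots,p_n\in C_q$ such that the points $z_i:=u_q(p_i)$ avoid $D$ and a prescribed finite subset of $u(C)$. Requiring that $p_i$ maps to $z_i$ for all $i$ lowers the dimension by at most $nv$. We obtain an irreducible variety $M\subset\operatorname{Mor}(C_q,Z)$ of dimension at least $n$, whose members satisfy the divisibility conditions and send each $p_i$ to $z_i$.

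\smallskip
{\it Step 4: Breaking at every $p_i$.} Fix a uniformizer $t_i$ at $p_i$ and regular parameters at $z_i$. The Taylor coefficients at $p_i$ of the members of $M$ are regular functions on $M$. For each fixed $i$ they separate the points of $M$, and finitely many of them already do so. Thus they generate a field of transcendence degree $\dim M\ge n$. We can therefore choose successively a Taylor coefficient $\phi_i$ at $p_i$ such that $\phi_1,\dots,\phi_n$ are algebraically independent over $\Bbbk$.

Complete the $\phi_i$ to a transcendence basis of $\Bbbk(M)$. Take the valuation given by minus the total degree on the purely transcendental subfield, and extend it to $\Bbbk(M)$. We obtain a discrete valuation ring $R\supset\Bbbk$ that contains none of the $\phi_i$.

Let $u_K$ be the generic member of $M$, over a finite extension $K$ of $\Bbbk(M)$. We mark the points of $u_K^{-1}(D)$. The normalized pullback of $Z'\to Z$ is a tame $\bG$-cover, so the graph of $u_K$ defines a twisted stable map to $C_q\times[Z'/\bG]$. After extending $R$, it has a balanced limit over an algebraically closed residue field. The coarse model $\mathcal{C}$ is birational over $C_q\times\operatorname{Spec}R$. Its special fiber is therefore a copy of $C_q$ with trees of rational curves attached.

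Let $T_i$ be the preimage of $p_i$ in the special fiber. Its image in $Z$ contains $z_i$. Suppose that this image is a point. By the rigidity lemma, the rational map $C_q\times\operatorname{Spec}R\dashrightarrow Z$ is then regular at the closed point over $p_i$. The parameters at $z_i$ pull back to $R[[t_i]]$, contrary to $\phi_i\notin R$. Hence $T_i$ is a tree with a non-contracted component whose image contains $z_i$. We take its point of attachment as the marking $\infty$.

\smallskip
{\it Step 5: The cost.} For a marked point $x$, write $\ord_xu_K^*P=j_Pn_{P,x}$, and put
\[
\operatorname{wt}(x):=\sum_Pn_{P,x}(a_P+\eta)\ge\eta.
\]
Let $x'$ be a point over $x$, and let $z'\in Z'$ be its image. By Abhyankar's lemma,
\[
\gamma_{x'}=\prod_{P\ni u_K(x)}\bigl(\gamma_{P'}^{j_P}\bigr)^{n_{P,x}},
\]
where $P'$ is a prime divisor over $P$ through $z'$. Subadditivity gives $a(\gamma_{x'},z')\le\operatorname{wt}(x)$. The left side does not change under specialization. Since $H-L$ is ample, we obtain
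\[
\operatorname{cost}(T_i)\le d_i:=H\cdot T_i+\sum_{x\text{ specializing into }T_i}\operatorname{wt}(x).
\]
The trees $T_i$ are disjoint, and $H$ is non-negative on the other components of the special fiber. Thus $\sum_id_i\le qd<nc_0$, and $d_i<c_0$ for some $i$. This $T_i$ is small, so $z_i\in W$. Since the $z_i$ avoid an arbitrary finite set, $W\cap u(C)$ is infinite.
\end{proof}

\section{Proofs of the main results}\label{sec--proofs}

\subsection{Comparison of the two bounds}

For a Hodge datum of type (A), let $V_\Q=\bigoplus_{c\in I}V_c$ be the isotypic decomposition. For $U\subset I$, let $g(U)$ be half the rank of $\bigoplus_{c\in U}V_c$, and let $v(U)$ be the dimension of its period image.

\begin{thm}\label{thm--core}
Consider a Hodge datum on $X$ that satisfies the Reid--Tai condition. Suppose that $\Omega_X^{v+kmr}$ has no invertible subsheaf of Iitaka dimension at least $v$.
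\begin{itemize}
\item[(A)] In type {\rm(A)}, there is $\Sigma\subset I$ with $g(\Sigma)\le6(v+1)$ and $v(I\setminus\Sigma)<v$.
\item[(S)] In type {\rm(S)}, we have $m\le N(\rho)(v+1)$.
\end{itemize}
\end{thm}

\begin{proof}
By Proposition \ref{prop--forms}, $K_Z+B+L$ is not big. Apply Proposition \ref{prop--upper} with $c_0=v+1+\tau$, and then Proposition \ref{prop--lower}. Since $1/\tau$ is an integer, we obtain a non-constant morphism $\widetilde T\to Y$ from a connected smooth curve, passing through a very general point $y$, with
\begin{equation}\label{eq--compare}
m\bigl(r-h^0(\widetilde T,E^\vee|_{\widetilde T})\bigr)\le(v+1)/\tau.
\end{equation}
The period map is an immersion at $y$. In type (S) it follows that $\deg E|_{\widetilde T}>0$. Then $h^0=0$ in \eqref{eq--compare}, which proves (S).

In type (A), let $\Sigma$ be the set of $c$ such that the period map of $V_c$ is not constant on $\widetilde T$. The period map attached to $I\setminus\Sigma$ contracts a curve through the general point $y$, so $v(I\setminus\Sigma)<v$. Write $E=\bigoplus E_c$. By \eqref{eq--compare}, it remains to show that $H^0(\widetilde T,E_c^\vee|_{\widetilde T})=0$ for $c\in\Sigma$.

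By \cite{Zu}, this space is $\operatorname{Gr}_F^0$ of the fixed part of $V_c$ on the preimage of $Y^\circ$ in $\widetilde T$. Suppose that the fixed part is nonzero. Its fiber at $y$ is the image of an idempotent Hodge endomorphism of $V_{c,y}$. As $y$ is very general, this endomorphism extends to $V_c$. Its image is a nonzero subvariation $V'\subset V_c$ whose period map is constant on $\widetilde T$. Since $V_c$ is isotypic, it is a direct summand of a power of $V'$. Hence $c\notin\Sigma$.
\end{proof}

We prove Theorem \ref{thm--main--abelian} in an equivariant form.

\begin{thm}\label{thm--equivariant}
Let $f\colon X_1\to S$ be a fibration whose general fibers have surjective Albanese map. Let $A$ be the Albanese variety of the geometric generic fiber, and let $v$ be the dimension of its period image. Suppose that $f$ is equivariant for a finite group $G_1\subset\operatorname{Aut}(X_1)$ such that $X_1/G_1$ satisfies $(*)$. Then every isotypic factor of $A^\flat$ has dimension at most $6(v+1)$, and $\dim A^\flat\le6v(v+1)$.
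\end{thm}

\begin{proof}
Let $I$ be the set of isotypic factors of $A^\flat$. They are defined over a finite cover of $S$. Fix a general point of this cover, and let $N_c$ be the image, in its cotangent space, of the codifferential of the period map of $c\in I$. Then $v(U)=\dim\sum_{c\in U}N_c$ for $U\subset I$. The group $\pi_1([S^\circ/G_1])$ permutes $I$ and preserves the functions $g(\cdot)$ and $v(\cdot)$.

A non-empty invariant subset $U\subset I$ defines an invariant subvariation of $R^1f_*\Q$, and $v(U)\ge1$. By Lemmas \ref{lem--construction} (2) and \ref{lem--no--forms}, Theorem \ref{thm--core} applies. We obtain $\Sigma\subset U$ with
\[
g(\Sigma)\le6(v+1),\qquad v(U\setminus\Sigma)<v(U).
\]
In particular $\Sigma\neq\emptyset$. Taking $U$ to be one orbit, we obtain the first assertion.

Now let $U$ be arbitrary. Call $J\subset U$ {\em closed} if $v(J\cup\{c\})>v(J)$ for every $c\in U\setminus J$. Equivalently, $J=\{c\in U\mid N_c\subset N\}$ for some subspace $N$. Translates and intersections of closed sets are closed, and $v(\cdot)$ is strictly increasing on closed sets. After shrinking $\Sigma$, we may assume that $U\setminus\Sigma$ is closed.

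Let $U'\subsetneq U$ be the intersection of all translates of $U\setminus\Sigma$. A strictly decreasing chain of closed sets from $U$ to $U'$ has at most $v(U)-v(U')$ steps. Hence $U\setminus U'$ is covered by that many translates of $\Sigma$, and
\[
g(U)-g(U')\le6(v+1)\bigl(v(U)-v(U')\bigr).
\]
The set $U'$ is invariant. Starting from $U=I$ and repeating until we reach the empty set, we obtain $g(I)\le6(v+1)v(I)\le6v(v+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm--main--abelian}]
Take $G_1=1$ in Theorem \ref{thm--equivariant}. If $A$ is simple and not constant, then either $A=A^\flat$ or $\dim A=1$. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm--main--symplectic}]
We may assume $m\ge N(\rho)$. By Lemmas \ref{lem--construction} (3) and \ref{lem--no--forms}, Theorem \ref{thm--core} gives $m\le N(\rho)(v+1)$. The period domain has dimension $\rho-2$, so $v+1\le\rho-1$.
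\end{proof}

For $K3^{[m]}$-type and generalized Kummer type we have $\rho\le22$ and $\rho\le6$, respectively. The numbers in the introduction come from $N(22)=66$ and $N(6)=18$.

\begin{proof}[Proof of Theorem \ref{thm--main--kodaira}]
We may assume in each case that $\kappa(X)\ne b$. Apply Lemma \ref{lem--construction} (1) to $R^1f_*\Q$, or to the transcendental part of $R^2f_*\Q$. Then $v=b$ and $v+kmr=\dim X$, so $\Omega_X^{v+kmr}=\omega_X$. If $\kappa(X)<b$, then Theorem \ref{thm--core} applies. In case (3), its conclusion contradicts the hypothesis. In cases (1) and (2), the set $\Sigma$ contains a non-constant factor, and it contains all of them if $b=1$. This again contradicts the hypothesis. Thus $\kappa(X)\ge b$. Easy addition gives the opposite inequality, since the general fibers have Kodaira dimension zero.\footnote{In Theorem \ref{thm--main--kodaira} (3) we require $\kappa(F)=0$ as part of the meaning of ``symplectic''. This holds whenever $F$ is birational to a symplectic variety. Without it, the proof gives $\kappa(X)\ge b$.}
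\end{proof}

\begin{proof}[Proof of Corollary \ref{cor--K-moduli}]
A resolution of $X$ has Kodaira dimension at most zero. If the moduli map is not constant, then $\Var(f)=1$, and we apply Theorem \ref{thm--main--kodaira} (2) and (3). In the symplectic case $\rho\le b_2-1$, since the fibers are projective.
\end{proof}

\subsection{Further applications}

\begin{cor}\label{cor--general--fiber}
Let $f\colon X\to S$ be a contraction of normal projective varieties such that $X$ satisfies $(*)$, and put $b=\dim S$. Suppose that the geometric generic fiber $F$ is klt with $K_F\sim_\Q0$. Then the Albanese variety $A$ of any quasi-\'etale cover of $F$ satisfies $\dim A^\flat\le6b(b+1)$.
\end{cor}

\begin{proof}
Passing to a higher cover replaces $A$ with an Abelian variety that has $A$ as an isogeny factor. So we may assume that the cover has trivial canonical divisor. It is defined over a finite extension of $\C(S)$. Let $X_1$ be an equivariant smooth model of the Galois closure of its function field over $\C(X)$, and let $X_1\to S_1$ be an equivariant model of the Stein factorization.

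A compositum of quasi-\'etale covers is quasi-\'etale. Hence the geometric generic fiber of $X_1\to S_1$ is birational to a variety with canonical singularities and trivial canonical divisor. Its Albanese map is surjective by \cite[Theorem 1]{Ka81}. Now apply Theorem \ref{thm--equivariant}.
\end{proof}

\begin{cor}
Fix $b$. Consider irreducible Calabi--Yau varieties, of all dimensions, that have a fibration in Abelian varieties over a base of dimension $b$ with no constant or elliptic factor. They form a birationally bounded family.
\end{cor}

\begin{proof}
By Theorem \ref{thm--main--abelian}, they have dimension at most $b+6b(b+1)$. In each fixed dimension, irreducible Calabi--Yau varieties fibered in Abelian varieties are birationally bounded \cite{EFGMS}.
\end{proof}

\subsection{Examples}\label{subsec--examples}

The examples come from one construction. Let $(\phi,\theta)$ be one of
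\[
(y^2-x^3,\ \tfrac16),\qquad(y^2-x^5,\ \tfrac3{10}),\qquad(y^2-x^3-z^7,\ \tfrac1{42}).
\]
Let $\phi_1,\dots,\phi_s$ be copies of $\phi$ in separate sets of variables, and let $\ell_1,\dots,\ell_s$ be nonzero linear forms in $t\in\mathbb{A}^v$.

\begin{lem}\label{lem--examples}
If $(\mathbb{A}^v,\theta\sum\operatorname{div}\ell_i)$ is klt, then the variety $X=\{\phi_i-x_i=\ell_i(t)\text{ for all }i\}$ is birational to a rationally connected variety.
\end{lem}

\begin{proof}
The quasi-homogeneous variety $X_0=\{\phi_i=\ell_i(t)\}$ is a normal complete intersection. The residue form on $\{\phi=c\}$ is holomorphic on a smooth projective model. By homogeneity, its squared $L^2$-norm is a constant times $|c|^{-2\theta}$. Hence the generator of $\omega_{X_0}$ is locally square integrable, and $X_0$ has rational singularities.

Homogenize the equations of $X$ with a new variable of weight one. The resulting cone contains $X_0$ as a Cartier divisor, so it has rational Gorenstein singularities \cite{El}. Its $\operatorname{Proj}$ is birational to $X$ and is of Fano type \cite[Proposition 42]{Ko04}, hence rationally connected \cite{Zh}.
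\end{proof}

\begin{ex}
\begin{enumerate}
\item Take $\phi=y^2-x^3$ and $6v-1$ general linear forms. The fibers over $\mathbb{A}^v$ are products of $6v-1$ pairwise non-isogenous, non-constant elliptic curves, and any $v$ of them have $v$ moduli. Every $\Sigma$ as in Theorem \ref{thm--core} then has $g(\Sigma)\ge5v$. So the coefficient $6$ there cannot be lowered below $5$.
\item Take $\phi=y^2-x^5$ and $n=\lceil5v/3\rceil-1$ general linear forms, each used twice. The square of a curve of genus two dominates its Jacobian, and the Jacobian of $y^2=x^5+x+t$ is geometrically simple \cite{Za}. We obtain an Abelian fibration with rationally connected total space, variation $v$, and $\dim A^\flat=2n\ge10v/3-2$.
\item Take $\phi=y^2-x^3-z^7$, $v=1$, and $\ell_1=\dots=\ell_m=t$ with $m\le41$. The surfaces $y^2=x^3+x+z^7+t$ form a non-isotrivial family of elliptic $K3$ surfaces. The relative Hilbert scheme of $m$ points is dominated by $X$, so it is rationally connected. Thus the bound $132$ for $K3^{[m]}$-type over a curve cannot be lowered below $41$.
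\end{enumerate}
\end{ex}

\begin{rem}
Elliptic factors must be excluded from a bound in terms of $\Var(f)$. The variety
\[
y_i^2=s_i(x_i^3+x_i+t)\qquad(1\le i\le g)
\]
is rational, and its projection to the coordinates $(s_1,\dots,s_g,t)$ is an Abelian fibration of relative dimension $g$ and variation one. Fixing $t$ gives a similar example with constant factors. In both examples the base is large. We have not proved that, for rationally connected $X$, the constant and elliptic factors are bounded in terms of $\dim S$.
\end{rem}

\begin{thebibliography}{EFGMS}
\bibitem[ACV]{ACV} D.~Abramovich, A.~Corti, A.~Vistoli, Twisted bundles and admissible covers, Comm. Algebra {\bf 31} (2003).
\bibitem[AV]{AV} D.~Abramovich, A.~Vistoli, Compactifying the space of stable maps, J. Amer. Math. Soc. {\bf 15} (2002).
\bibitem[BB]{BB} W.~Baily, A.~Borel, Compactification of arithmetic quotients of bounded symmetric domains, Ann. of Math. {\bf 84} (1966).
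\bibitem[BFMT]{BFMT} B.~Bakker, S.~Filipazzi, M.~Mauri, J.~Tsimerman, Baily--Borel compactifications of period images and the b-semiampleness conjecture, arXiv:2508.19215.
\bibitem[Bo]{Bo} A.~Borel, Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem, J. Differential Geom. {\bf 6} (1972).
\bibitem[BDPP]{BDPP} S.~Boucksom, J.-P.~Demailly, M.~P\u{a}un, T.~Peternell, The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension, J. Algebraic Geom. {\bf 22} (2013).
\bibitem[Ca]{Ca} F.~Campana, Fundamental group and positivity of cotangent bundles of compact K\"ahler manifolds, J. Algebraic Geom. {\bf 4} (1995).
\bibitem[CP]{CP} F.~Campana, M.~P\u{a}un, Orbifold generic semi-positivity: an application to families of canonically polarized manifolds, Ann. Inst. Fourier {\bf 65} (2015).
\bibitem[CHM]{CHM} L.~Caporaso, J.~Harris, B.~Mazur, Uniformity of rational points, J. Amer. Math. Soc. {\bf 10} (1997).
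\bibitem[CT]{CT} J.-C.~Chen, H.-H.~Tseng, Cone theorem via Deligne--Mumford stacks, Trans. Amer. Math. Soc. {\bf 361} (2009).
\bibitem[De]{De} P.~Deligne, Th\'eorie de Hodge II, Publ. Math. IH\'ES {\bf 40} (1971).
\bibitem[El]{El} R.~Elkik, Singularit\'es rationnelles et d\'eformations, Invent. Math. {\bf 47} (1978).
\bibitem[EFGMS]{EFGMS} P.~Engel, S.~Filipazzi, F.~Greer, M.~Mauri, R.~Svaldi, Boundedness of some fibered K-trivial varieties, preprint (2025).
\bibitem[FG]{FG} B.~Fantechi, L.~G\"ottsche, Orbifold cohomology for global quotients, Duke Math. J. {\bf 117} (2003).
\bibitem[FF]{FF} O.~Fujino, T.~Fujisawa, Variations of mixed Hodge structure and semipositivity theorems, Publ. Res. Inst. Math. Sci. {\bf 50} (2014).
\bibitem[HH1]{HH1} K.~Hashizume, M.~Hattori, On boundedness and moduli spaces of K-stable Calabi--Yau fibrations over curves, Geom. Topol. {\bf 29} (2025).
\bibitem[HH2]{HH2} K.~Hashizume, M.~Hattori, K-moduli of quasimaps and on quasi-projectivity of K-moduli of Calabi--Yau fibrations over curves, preprint (2025).
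\bibitem[Hat]{Hat26} M.~Hattori, On positivity of CM line bundles on the moduli space of klt good minimal models with $\kappa=1$, arXiv:2601.18208.
\bibitem[HM]{HM} M.~Hattori, Y.~Maeda, K-moduli wall crossing for quasimaps to a projective variety, arXiv:2610.10784.
\bibitem[JLR]{JLR} E.~Jovanovic, B.~Lehmann, E.~Riedl, Optimal bounds in bend-and-break, preprint (2025).
\bibitem[Ka81]{Ka81} Y.~Kawamata, Characterization of Abelian varieties, Compositio Math. {\bf 43} (1981).
\bibitem[Ka85]{Ka85} Y.~Kawamata, Minimal models and the Kodaira dimension of algebraic fiber spaces, J. Reine Angew. Math. {\bf 363} (1985).
\bibitem[Ko96]{Ko96} J.~Koll\'ar, {\em Rational curves on algebraic varieties}, Springer, 1996.
\bibitem[Ko04]{Ko04} J.~Koll\'ar, Seifert $G_m$-bundles, preprint (2004).
\bibitem[KL]{KL} J.~Koll\'ar, M.~Larsen, Quotients of Calabi--Yau varieties, in {\em Algebra, arithmetic, and geometry}, Vol.~II, Birkh\"auser, 2009.
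\bibitem[Ma]{Ma} S.~Ma, Universal abelian variety and Siegel modular forms, Osaka J. Math. {\bf 58} (2021).
\bibitem[Mat]{Mat} D.~Matsushita, On fibre space structures of a projective irreducible symplectic manifold, Topology {\bf 38} (1999).
\bibitem[MM]{MM} Y.~Miyaoka, S.~Mori, A numerical criterion for uniruledness, Ann. of Math. {\bf 124} (1986).
\bibitem[PSS]{PSS} F.~Poon, R.~Salvati Manni, G.~Sankaran, Slopes of Siegel cusp forms and geometry of compactified Kuga varieties, preprint (2021).
\bibitem[St]{St} J.~Steenbrink, Limits of Hodge structures, Invent. Math. {\bf 31} (1976).
\bibitem[Tai]{Tai} Y.-S.~Tai, On the Kodaira dimension of the moduli space of Abelian varieties, Invent. Math. {\bf 68} (1982).
\bibitem[Xu]{Xu} K.~Xu, Picard ranks and Hodge numbers of Calabi--Yau varieties, arXiv:2611.30618.
\bibitem[Za]{Za} Yu.~Zarhin, Hyperelliptic Jacobians without complex multiplication, Math. Res. Lett. {\bf 7} (2000).
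\bibitem[Zh]{Zh} Q.~Zhang, Rational connectedness of log $\Q$-Fano varieties, J. Reine Angew. Math. {\bf 590} (2006).
\bibitem[Zhu]{Zhu} H.~Zhu, Boundedness of polarized log Calabi--Yau fibrations, arXiv:2610.13178.
\bibitem[Zu]{Zu} S.~Zucker, Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric, Ann. of Math. {\bf 109} (1979).
\end{thebibliography}

\end{document}
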